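\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{{\bf 1}}
\newcommand{\mi}{\mathfrak m}
\newcommand{\Ma}{\mathfrak M}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}

\begin{document}
\title[Discrete restriction below the tenth moment]{Discrete Fourier restriction for KdV equations below the tenth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured discrete restriction estimate for the curve $(n,n^3)$ for all $p\geq 49/5$. It was known for $p\geq 10$. At the critical exponent we reduce the loss in the eighth moment to $N^{9/20+\e}$. For constant coefficients we bound the eighth moment by $N^{17/4+\e}$ and obtain the conjectured bound for $p\geq 26/3$, improving Wooley's exponents $13/3$ and $9$.
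\end{abstract}

\maketitle

\section{Introduction}

For $p\geq 2$, let $A_{p,N}$ be the least constant such that
\begin{equation}
\sum_{n=-N}^{N}\left|\widehat f(n,n^3)\right|^2\leq A_{p,N}\|f\|_{p'}^2
\end{equation}
for all $f\in L^{p'}(\T^2)$. The discrete restriction conjecture for the KdV equation predicts that, for every $p\geq 8$ and $\e>0$,
\begin{equation}\label{conj}
A_{p,N}\leq C_{p,\e}N^{1-\frac 8p+\e}.
\end{equation}
Bourgain \cite{B} proved that $A_{6,N}\leq C_\e N^\e$. The bound (\ref{conj}) was established by Hu and Li \cite{HL} for $p\geq 14$, by Lai and Ding \cite{LD} for $p\geq 12$, and by Hughes and Wooley \cite{HW} for $p\geq 10$. Our main result goes below the tenth moment.

\begin{theorem}\label{thm1}
The estimate (\ref{conj}) holds for every $p\geq 49/5$.
\end{theorem}

Write $e(z)=e^{2\pi iz}$. By duality, Theorem \ref{thm1} is the periodic Strichartz estimate
\begin{equation}\label{Stri}
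\int_{\T^2}\Big|\sum_{n=-N}^N a_ne(nx+n^3t)\Big|^p dx\,dt\leq C_{p,\e}N^{\frac p2-4+\e}\Big(\sum_n|a_n|^2\Big)^{\frac p2}
\end{equation}
for $p\geq 49/5$. The choice $a_n=1$ shows that the exponent $\frac p2-4$ cannot be lowered.

At $p=8$, interpolation between the sixth and tenth moments gives a loss of $N^{1/2+\e}$. Lai and Wu \cite{LW} recently replaced $1/2$ by $1/2-1/47500$. Theorem \ref{thm1} rests on the following stronger bound.

\begin{theorem}\label{thm2}
For every $\e>0$ and all complex $a_n$,
$$
\int_{\T^2}\Big|\sum_{n=-N}^N a_ne(nx+n^3t)\Big|^8 dx\,dt\leq C_\e N^{\frac 9{20}+\e}\Big(\sum_n|a_n|^2\Big)^{4}.
$$
\end{theorem}

More is known for the unweighted sum
$$
K_N(x,t)=\sum_{1\leq n\leq N}e(nx+n^3t).
$$
Hua \cite{Hua} found the order of its tenth moment, up to $N^\e$. Wooley \cite{W1} did so for the ninth moment, and he bounded the eighth by $N^{13/3+\e}$. Maldague \cite{M} extended the ninth moment estimate to bounded coefficients. We improve both of Wooley's exponents.

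\begin{theorem}\label{thm3}
For every $\e>0$,
$$
\int_{\T^2}|K_N|^8\leq C_\e N^{\frac{17}4+\e},\qquad\text{and}\qquad
\int_{\T^2}|K_N|^p\leq C_{p,\e}N^{p-4+\e}\quad\text{for } p\geq \frac{26}3.
$$
\end{theorem}

We do not reach the full conjecture. The estimate (\ref{conj}) remains open for $8\leq p<49/5$, and the bound $N^{4+\e}$ for the eighth moment of $K_N$ is open as well.

The proofs have three ingredients. The first is the conjectured $L^8$ bound on the set where the sum exceeds $4N^{1/4}\|a\|_2$. Maldague \cite[Theorem 2]{M} proved such a bound with $N^{1/4}\|a\|_4$ in the role of $\|a\|_2$. We use the same factorization, which also underlies \cite{HW}, and reach $\ell^2$ by sorting differences according to their weight.

The second is a new minor arc estimate for $K_N$. Wooley \cite{W1} lifts the problem to Vinogradov's mean value theorem by averaging over translations. We first split $K_N$ into residue classes, using a congruence version of the high-low method \cite{GMW,M}, and then average over the modulus as well. This second average is in the spirit of Burgess \cite{Bu}, and it gains a factor $N^{1/4}$.

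The third ingredient treats coefficients with sparse support. From Lai and Wu \cite{LW} we take the graph on triple sums, the count of common neighbors in it, the use of chords divisible by a prime, and the plan of comparing dense supports with the full interval. We replace their additive combinatorics by an auxiliary polynomial that is forced to vanish by congruences, as in the work of Heath-Brown \cite{HB} and Walsh \cite{Wa}.

Throughout, $N\geq 2$ unless stated otherwise, and $X\lesssim Y$ means that $X\leq C_\e N^\e Y$ for every $\e>0$. We write $X\ll Y$ when there is no factor $N^\e$. For $T\subset\T$, the symbol $\int_T$ applied to a function of $(x,t)$ denotes the integral over $x\in\T$, $t\in T$. Finally, $\|\theta\|$ is the distance from $\theta$ to $\Z$, and $\gamma(n)=(n,n^3)$.

\section{Proof of Theorem \ref{thm1}}

By the triangle inequality and the symmetry $(x,t)\mapsto(-x,-t)$, it is enough to prove Theorems \ref{thm1} and \ref{thm2} for
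\begin{equation}\label{defF}
F(x,t)=\sum_{n=1}^Na_ne(nx+n^3t),\qquad \sum_n|a_n|^2=1 .
\end{equation}
We put $a_n=0$ outside $[1,N]$. The first lemma is classical; see \cite{B,Hua}.

\begin{lemma}\label{lem6}
A point of $\Z^2$ has $\lesssim 1$ representations as $\gamma(x)+\gamma(y)+\gamma(z)$ with $1\leq x,y,z\leq N$. Consequently $\|F\|_6\lesssim 1$.
\end{lemma}

\begin{proof}
If the point is $(s,k)$, then $s^3-k=3(x+y)(y+z)(z+x)>0$, and the divisor bound applies. The second claim follows from Parseval's identity for $F^3$ and the Cauchy--Schwarz inequality.
\end{proof}

Write $|F|^2=1+\sum_{0<|h|<N}G_h(t)e(hx)$, where
$$
G_h(t)=\sum_na_{n+h}\overline{a_n}\,e\big(t((n+h)^3-n^3)\big).
$$
Let $w(h)=\sum_n|a_{n+h}a_n|^2$, so that $\sum_hw(h)=1$. For a set $D$ of nonzero integers define
$$
\Lambda_D(t)=\sum_{h\in D}\left(|G_h(t)|^2-w(h)\right).
$$

\begin{lemma}\label{lemvar}
We have $\int_\T\Lambda_D(t)^2dt\lesssim\sum_{h\in D}w(h)^2\leq\max_{h\in D}w(h)$.
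\end{lemma}

\begin{proof}
Expanding the squares gives
$$
\Lambda_D(t)=\sum_{h\in D}\sum_{n\neq m}a_{n+h}\overline{a_n}\,\overline{a_{m+h}}a_m\,e\big(3th(n-m)(n+m+h)\big).
$$
In every nonzero term $n+m+h>0$, so the frequency is a nonzero integer of size $O(N^3)$. Each such integer comes from $\lesssim 1$ triples $(h,n,m)$. Now apply Parseval's identity and the Cauchy--Schwarz inequality.
\end{proof}

This is enough to control the high level sets of $F$.

\begin{proposition}\label{prophigh}
For $F$ as in (\ref{defF}),
$$
\int_{\{|F|>4N^{1/4}\}}|F|^8\lesssim 1 .
$$
\end{proposition}

\begin{proof}
List the integers $0<|h|<N$ as $h_1,h_2,\dots$ in order of decreasing $w(h)$. Then $w(h_j)\leq 1/j$. For $1\leq 2^i<2N$ put $D_i=\{h_j:2^i\leq j<2^{i+1}\}$ and
$$
F_i(x,t)=\sum_{h\in D_i}G_h(t)e(hx),\qquad \Sigma_i(t)=\sum_{h\in D_i}|G_h(t)|^2 .
$$
Then $|F_i|^2\leq 2^i\Sigma_i$ and $\int_\T|F_i|^2dx=\Sigma_i$. Where $\Sigma_i>2$ we have $\Sigma_i\leq 2\Lambda_{D_i}$, so Lemma \ref{lemvar} gives
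\begin{equation}\label{Fi}
\int_{\{\Sigma_i>2\}}|F_i|^4\leq 2^{i+2}\int_\T\Lambda_{D_i}^2dt\lesssim 1 .
\end{equation}
Where $\Sigma_i\leq 2$ we have $|F_i|\leq 2^{(i+1)/2}$, and these bounds sum to at most $7N^{1/2}$. Hence
$$
|F|^2\leq 8N^{1/2}+\Xi,\qquad \Xi=\sum_i|F_i|\Id_{\{\Sigma_i>2\}} .
$$
If $|F|>4N^{1/4}$, it follows that $|F|^2\leq 2\Xi$. By (\ref{Fi}), $\|\Xi\|_4\lesssim 1$.
\end{proof}

Theorem \ref{thm1} now follows from Theorem \ref{thm2}. Split $\T^2$ at the level $|F|=4N^{1/4}$ and use $|F|\leq N^{1/2}$ on the upper part. For $p\geq 8$ this gives
$$
\int_{\T^2}|F|^p\lesssim N^{\frac{p-8}4+\frac 9{20}}+N^{\frac{p-8}2}.
$$
The second term dominates when $p-8\geq 9/5$, which proves (\ref{Stri}).

\section{Proof of Theorem \ref{thm2}}\label{sec3}

For a nonempty set $A\subset\{1,\dots,N\}$ we write
$$
M=|A|,\qquad F_A=\sum_{n\in A}e(nx+n^3t),\qquad E(A)=M^{-4}\int_{\T^2}|F_A|^8 .
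$$
Sparse sets are handled by the next proposition, which is proved in Section \ref{secsparse}.

\begin{proposition}\label{propsparse}
For every $A$, we have $E(A)\lesssim N^{2/5}+M^{1/2}$.
\end{proposition}

For dense sets we need a minor arc estimate. Define
$$
\Ma(Q)=\Ma_N(Q)=\{t\in\T:\|qt\|\leq QN^{-3}\text{ for some integer }1\leq q\leq Q\},
$$
and let $\mi(Q)=\mi_N(Q)$ be its complement. Note that $|\Ma(Q)|\leq 2Q^2N^{-3}$.

\begin{proposition}\label{propminor}
For every $\e>0$, all real $N\geq 1$ and all $0<Q\leq N^{5/4}$,
$$
\int_{\mi(Q)}|K_N|^{12}\leq C_\e N^{8+\e}Q^{-1}.
$$
\end{proposition}

The range $Q\leq N$ is due to Wooley \cite[Theorem 1.2]{W1}. We postpone the proof to Section \ref{secminor}, and use the estimate in the following form.

\begin{lemma}\label{lemshell}
Suppose that $M\geq N^{1/2}$, and put $u=M^{-1/2}F_A$ and $v=N^{-1/2}K_N$. Then
\begin{equation}\label{major}
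\int_{\Ma(N)}|v|^8\lesssim 1 .
\end{equation}
Moreover, $\mi(N)$ is covered by $O(\log N)$ sets $T$, for each of which there is $Z\geq 1$ with
\begin{equation}\label{shell}
\int_T|u|^6\lesssim Z^{-1},\qquad \int_T|v|^{12}\lesssim ZN^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Apply the previous section to $F=u$. Here $w(h)\leq 1/M$, and $\int_\T|u|^4dx\leq 2+\Lambda_D(t)$, where $D$ consists of all nonzero integers. By Lemma \ref{lemvar}, every measurable $T\subset\T$ satisfies
\begin{equation}\label{slice}
\int_T|u|^4\lesssim |T|+|T|^{1/2}M^{-1/2}.
\end{equation}
With $A=\{1,\dots,N\}$ this gives $\int_{\Ma(N)}|v|^4\lesssim N^{-1}$. Splitting at the level $4N^{1/4}$ and using Proposition \ref{prophigh}, we get (\ref{major}), which is also \cite[Lemma 2.3]{W1}.

For $T=\mi(N^{5/4})$ take $Z=1$, and use Lemma \ref{lem6} and Proposition \ref{propminor}. The rest of $\mi(N)$ is covered by the sets $T=\Ma(2Q)\cap\mi(Q)$ with $Q=2^jN\leq N^{5/4}$, $j\geq 0$. For these take $Z=N^{5/4}/Q\leq N^{1/4}$. The bound for $v$ is Proposition \ref{propminor}. Since $|T|\leq 8N^{-1/2}Z^{-2}$, Proposition \ref{prophigh} and (\ref{slice}) give
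$$
\int_T|u|^6\lesssim N^{1/2}\int_T|u|^4+N^{-1/2}\lesssim Z^{-2}+N^{1/4}M^{-1/2}Z^{-1}+N^{-1/2}\ll Z^{-1}.\qedhere
$$
\end{proof}

\begin{proposition}\label{propdense}
If $M\geq N^{1/2}$, then $E(A)\lesssim (N/M)^2N^{1/4}+(N/M)^4$.
\end{proposition}

\begin{proof}
Even moments count solutions of equations, so $\int|F_A|^8\leq\int|F_A|^4|K_N|^4$. In other words,
$$
E(A)\leq (N/M)^2\int_{\T^2}|u|^4|v|^4 .
$$
By H\"older's inequality and (\ref{shell}), each set $T$ contributes $\lesssim Z^{-2/3}(ZN^{3/4})^{1/3}\leq N^{1/4}$ to the integral. By the Cauchy--Schwarz inequality and (\ref{major}), $\Ma(N)$ contributes $\lesssim E(A)^{1/2}$. Thus $E(A)\lesssim (N/M)^2\big(N^{1/4}+E(A)^{1/2}\big)$, and the claim follows.
\end{proof}

Use Proposition \ref{propsparse} when $M\leq N^{9/10}$ and Proposition \ref{propdense} otherwise. In both cases $E(A)\lesssim N^{9/20}$.

Now let $F$ be as in (\ref{defF}). The terms with $|a_n|\leq 1/N$ contribute at most $1$ to $|F|$. The remaining indices fall into $O(\log N)$ sets $A_j=\{n:2^{-j-1}<|a_n|\leq 2^{-j}\}$, and $4^{-j}|A_j|\leq 4$. By orthogonality, the part of $F$ supported on $A_j$ has eighth moment at most
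$$
2^{-8j}|A_j|^4E(A_j)\lesssim N^{9/20}.
$$
The triangle inequality completes the proof of Theorem \ref{thm2}.

\section{The estimates of Hua and Wooley}

We now prove Theorem \ref{thm3}. Its first assertion is Proposition \ref{propdense} with $M=N$. For the second, apply Lemma \ref{lemshell} with $A=\{1,\dots,N\}$, so that $u=v$. On each set $T$,
$$
\int_T|v|^{26/3}\leq\Big(\int_T|v|^6\Big)^{5/9}\Big(\int_T|v|^{12}\Big)^{4/9}\lesssim Z^{-1/9}N^{1/3}\leq N^{1/3}.
$$
On $\Ma(N)$ the same bound follows from (\ref{major}) and $|v|\leq N^{1/2}$. Therefore $\int|K_N|^{26/3}\lesssim N^{14/3}$. Larger $p$ follow from $|K_N|\leq N$.

\section{Proof of Proposition \ref{propminor}}\label{secminor}

The only deep input is the cubic case of the main conjecture in Vinogradov's mean value theorem, proved by Wooley \cite{W2} (see also \cite{BDG}). For $L\geq 1$ it gives
\begin{equation}\label{VMV}
\int_{\T^3}\Big|\sum_{|j|\leq L}e(\alpha_1j+\alpha_2j^2+\alpha_3j^3)\Big|^{12}d\alpha\leq C_\e L^{6+\e}.
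\end{equation}
We also need an elementary restriction estimate modulo $q$. As usual, $\omega(q)$ is the number of prime factors of $q$.

\begin{lemma}\label{lemq}
If $q$ is squarefree and $3\nmid q$, then for all complex $c_b$,
$$
\frac1{q^2}\sum_{i,j\bmod q}\Big|\sum_{b\bmod q}c_b\,e\Big(\frac{ib+jb^3}q\Big)\Big|^4\leq 3^{\omega(q)}\Big(\sum_b|c_b|^2\Big)^2 .
$$
\end{lemma}

\begin{proof}
Let $q$ be prime. If $\gamma(b_1)+\gamma(b_2)\equiv\gamma(b_3)+\gamma(b_4)$, then $3(b_1+b_2)(b_1-b_3)(b_1-b_4)\equiv 0$. So the quadruple has one of the forms $(b,-b,b',-b')$, $(b,b',b,b')$, $(b,b',b',b)$. Each form contributes at most $(\sum|c_b|^2)^2$.

For general $q$, the Chinese remainder theorem writes the operator as a tensor product over the primes dividing $q$. By Minkowski's inequality, its norm from $\ell^2$ to $L^4$ is at most the product of the norms of the factors.
\end{proof}

Fix $\e>0$ and an integer $r\geq 1/\e$. In this section constants may depend on $r$, and $N$ is large in terms of $r$. Put
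$$
P=N^{1/4},\qquad P_0=P^{1/r},\qquad Z=P_0N^{5/4}/Q\geq P_0 .
$$
Let $\mathcal L$ be the set of products $\ell=p_1\cdots p_r$, where $p_i$ is a prime in $(2^iP_0,2^{i+1}P_0]$. Then $P<\ell\ll P$ and $|\mathcal L|\gg P(\log N)^{-r}$. For $(b,m)=1$ let $K_{m,b}$ be the part of $K_N$ with $n\equiv b\pmod m$. We write $\sum^*_b$ for a sum over the reduced classes modulo $m$.

\subsection{Good moduli}
For a positive integer $m$, consider the lattice
$$
\Omega_m(t)=\left\{\big(nN^{-3/2},\,(nt-a)N^{3/2}\big):n,a\in\Z,\ m^2\mid n\right\},
$$
which has covolume $m^2$. Let $\delta_m(t)$ be the length of its shortest nonzero vector in the maximum norm, and set
$$
\G_m=\{t\in\T:\delta_m(t)\geq P/Z\}.
$$
The set $\G_m$ has period $m^{-2}$, and $\G_\ell\subset\G_m$ whenever $\ell\mid m$. The next lemma is a simple non-divergence argument, and it is the reason for using moduli with many prime factors.

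\begin{lemma}\label{lemgood}
Every $t\in\mi(Q)$ lies in $\G_\ell$ for at least half of the $\ell\in\mathcal L$.
\end{lemma}

\begin{proof}
Let $m=p_1\cdots p_{i-1}$, with $m=1$ if $i=1$. We claim that all but $O(1)$ choices of $p=p_i$ satisfy
\begin{equation}\label{step}
\delta_{mp}(t)\geq\min\big(m,\ p^2\delta_m(t)\big).
\end{equation}
The lattice $\Omega_m(t)$ has $O(1)$ primitive vectors of length less than $m$. This is clear if they are collinear. Otherwise one of them is independent of a shortest vector, which forces $m^2\leq 2m\delta_m(t)$, and then the ball of radius $m$ contains $O(1)$ lattice points.

Each of these primitive vectors has $0<|n|\leq N^2$, so its $n$ has $O(1)$ prime factors larger than $P_0$. Discard these primes. For any other $p$, a nonzero vector of $\Omega_{mp}(t)$ of length less than $m$ is $j$ times a primitive vector of $\Omega_m(t)$ with $p\nmid n$. Hence $p^2\mid j$, and (\ref{step}) follows.

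For at least half of the $\ell\in\mathcal L$, (\ref{step}) holds at all $r$ steps. By induction on $i$ we then have $\delta_{p_1\cdots p_i}(t)\geq\min(P_0^{i-1},P_0^{2i}\delta_1(t))$. Since $t\in\mi(Q)$, we also have $\delta_1(t)>QN^{-3/2}$. Thus $\delta_\ell(t)\geq\min(P/P_0,Q/N)\geq P/Z$.
\end{proof}

\subsection{The average over residue classes and moduli}
Put
$$
J(m)=\sum_b{}^*\int_{\G_m}|K_{m,b}|^{12}.
$$

\begin{lemma}\label{lemlift}
We have $\displaystyle\sum_{P<m\leq N,\ 3\nmid m}m^4J(m)\lesssim ZN^6$.
\end{lemma}

\begin{proof}
Let $P\leq R<N$ and $L=N/R$. Below, $m$ runs over $R<m\leq\min(2R,N)$ with $3\nmid m$. It suffices to show that
\begin{equation}\label{goal}
\sum_mJ(m)\lesssim ZR^2L^6 .
\end{equation}
Define
$$
H(\alpha_2,\alpha_3)=\int_\T\Big|\sum_{|j|\leq L}e(\alpha_1j+\alpha_2j^2+\alpha_3j^3)\Big|^{12}d\alpha_1 .
$$
Take $y\in[1,N]$ with $y\equiv b\pmod m$, and write $n=y+mj$ in $K_{m,b}$. Then $j$ runs over a subinterval of $[-L,L]$, and up to a constant the phase is
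$$
(mx+3y^2mt)j+3ym^2tj^2+m^3tj^3 .
$$
Partial sums of Fourier series are uniformly bounded on $L^{12}(\T)$, by M. Riesz's theorem. Hence $\int_\T|K_{m,b}|^{12}dx\ll H(3ym^2t,m^3t)$. There are $\gg L$ choices of $y$ for each $b$, so
\begin{equation}\label{Hnu}
\sum_mJ(m)\ll\frac1L\int_{\T^2}H\,d\nu ,
\end{equation}
where $\nu$ is the measure
$$
\nu(B)=\sum_m\sum_{\substack{1\leq y\leq N\\(y,m)=1}}\left|\{t\in\G_m:(3ym^2t,m^3t)\in B\}\right| .
$$
We claim that every box $B$ with sides $L^{-2}$ and $L^{-3}$ satisfies
\begin{equation}\label{box}
\nu(B)\ll ZNRL^{-5}.
\end{equation}
Grant this for a moment. The function $H$ is a nonnegative trigonometric polynomial of degrees $O(L^2)$ and $O(L^3)$. So $H=H*\phi$ for a de la Vall\'ee Poussin kernel $\phi$ with
$$
|\phi(\alpha_2,\alpha_3)|\ll L^5(1+L^2\|\alpha_2\|)^{-2}(1+L^3\|\alpha_3\|)^{-2}.
$$
Then (\ref{box}) and (\ref{VMV}) give $\int H\,d\nu\ll ZNR\int H\lesssim ZNRL^6$. With (\ref{Hnu}) this proves (\ref{goal}).

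To prove (\ref{box}), first fix $(m,y)$. Write $m^2t\equiv(\alpha+i)/m$ modulo $1$, with $0\leq\alpha<1$ and $0\leq i<m$. Then $m^3t\equiv\alpha$. For fixed $\alpha$, the $m$ points $3y(\alpha+i)/m$ are equally spaced in $\T$, because $(3y,m)=1$. Hence the pair $(m,y)$ contributes at most $L^{-3}(R^{-1}+L^{-2})$ to $\nu(B)$. If $R\geq L^2$, summing over the $O(RN)$ pairs gives (\ref{box}). If $R<L^2$, it suffices to show that $O(ZR^4/N)$ pairs contribute.

Fix a contributing pair $(m_0,y_0)$ and $t_0\in\G_{m_0}$ with $(3y_0m_0^2t_0,m_0^3t_0)\in B$. If $(m,y)$ also contributes, then the form $m\alpha_2-3y\alpha_3$ vanishes modulo $1$ at some point of $B$. Evaluating it at the point given by $t_0$, we find
$$
\|qm_0^2t_0\|\ll RL^{-2}+NL^{-3}\ll R^3N^{-2},\qquad q=3(my_0-ym_0),\quad |q|\ll RN .
$$
Since $(y_0,m_0)=1$, the integer $q$ determines $m$ modulo $m_0$. So it determines $m$, and then $y$. Each such $q$ gives a different vector of $\Omega_{m_0}(t_0)$, with $n=qm_0^2$, of length $O(\varrho)$, where $\varrho=R^3N^{-1/2}=R^3P^{-2}$. The number of these vectors is
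$$
\ll 1+\frac{\varrho}{\delta_{m_0}(t_0)}+\frac{\varrho^2}{m_0^2}\leq 1+Z\frac{R^3}{P^3}+\frac{R^4}{P^4}\ll\frac{ZR^4}N .
$$
This proves (\ref{box}) and the lemma.
\end{proof}

\subsection{A square function estimate}
Let $K^\ell$ be the part of $K_N$ with $(n,\ell)=1$. Let $\mathcal M(\ell)$ be the set of $m\leq N$ that have the same prime factors as $\ell$. For $\ell\in\mathcal L$ it has $O(1)$ elements.

\begin{lemma}\label{lemsq}
For every $\ell\in\mathcal L$,
$$
\int_{\G_\ell}|K^\ell|^{12}\lesssim P^3N^6+P^4\sum_{m\in\mathcal M(\ell)}m^4J(m).
$$
\end{lemma}

\begin{proof}
Let $g=\sum^*_b|K_{\ell,b}|^2$, so that $|K^\ell|^2\leq\ell g$. By Lemma \ref{lem6}, the region $g\leq 2N$ contributes at most $(2\ell N)^3\int|K^\ell|^6\lesssim P^3N^6$.

Let $U$ be the set of $(x,t)$ with $t\in\G_\ell$ and $g>2N$. Both $U$ and $g$ are invariant under translation by $\ell^{-1}\Z^2$. We average over these translations and apply Lemma \ref{lemq} with $c_b=K_{\ell,b}(x,t)$ on the reduced classes. This gives
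\begin{equation}\label{g6}
\iint_U|K^\ell|^{12}\leq\ell^4\iint_Ug^4|K^\ell|^4\ll P^4\iint_Ug^6 .
\end{equation}
Expand $g$ as a sum over pairs $n\equiv n'\pmod\ell$ that are coprime to $\ell$. The diagonal contributes at most $N$. For $m\in\mathcal M(\ell)$, let $g_m$ be the sum over the pairs with $n-n'=mh'$ and $(h',\ell)=1$. Every off-diagonal pair belongs to exactly one $g_m$, so $g\leq 2\sum_m|g_m|$ on $U$. Since $\G_\ell\subset\G_m$, it remains to prove that
\begin{equation}\label{gm}
\int_{\G_m}|g_m|^6\ll m^4J(m).
\end{equation}

For a reduced class $b$ modulo $m$, let $\Pi_b$ be the Fourier projection onto
$$
\{(h,k)\in\Z^2:\ m\mid h,\ (h/m,\ell)=1,\ k\equiv 3b^2h\ (\mathrm{mod}\ m^2)\}.
$$
All frequencies of $|K_{m,b}|^2$ satisfy the first and third conditions. Hence $g_m=\sum^*_b\Pi_b(|K_{m,b}|^2)$.

Consider the operator $(\phi_b)\mapsto\sum^*_b\Pi_b\phi_b$. A frequency in the set above determines $b^2$ modulo $m$, so it belongs to at most $2^r$ of these sets. Thus the operator has norm $O(1)$ from $\ell^2L^2$ to $L^2$. By M\"obius inversion, $\Pi_b$ is a signed sum of $2^r$ projections onto sublattices of $\Z^2$, and each of these is an average over a finite group of translations. Thus the operator has norm $O(m)$ from $\ell^\infty L^\infty$ to $L^\infty$. The Riesz--Thorin theorem gives
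$$
\Big\|\sum_b{}^*\,\Pi_b\phi_b\Big\|_6^6\ll m^4\sum_b{}^*\,\|\phi_b\|_6^6 .
$$
The frequencies of $\Id_{\G_m}(t)$ lie in $\{0\}\times m^2\Z$, so multiplication by this function commutes with $\Pi_b$. Taking $\phi_b=\Id_{\G_m}(t)|K_{m,b}|^2$ yields (\ref{gm}).
\end{proof}

\subsection{The induction}
The sets $\mathcal M(\ell)$ are pairwise disjoint. Lemmas \ref{lemlift} and \ref{lemsq} therefore give
\begin{equation}\label{avg}
\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}\int_{\G_\ell}|K^\ell|^{12}\lesssim ZP^3N^6=P_0N^8Q^{-1}.
\end{equation}
Let $I(N,Q)$ denote the integral in Proposition \ref{propminor}. We have
$$
K_N(x,t)=K^\ell(x,t)-\sum_{d\mid\ell,\ d>1}\mu(d)K_{N/d}(dx,d^3t),
$$
and every $d$ in this sum exceeds $P_0$. Directly from the definition, $t\in\mi_N(Q)$ implies $d^3t\in\mi_{N/d}(Q/d^3)$. Also $Q/d^3\leq(N/d)^{5/4}$ and $P_0\leq N^{\e/4}$. By Lemma \ref{lemgood} and (\ref{avg}), there is a constant $C=C(\e)$ such that, for all large $N$,
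$$
I(N,Q)\leq CN^{8+\e}Q^{-1}+C\max_{P_0<d\leq N}I(N/d,Q/d^3).
$$
If the proposition holds with constant $C_\e$ at all lengths up to $N/2$, the last term is at most $CP_0^{-5}C_\e N^{8+\e}Q^{-1}$. Choose $N_0$ so large that the recursion holds and $CP_0^{-5}\leq 1/2$ for $N\geq N_0$. Then choose $C_\e\geq 2C$ large enough to cover $N\leq N_0$. The induction closes, and Proposition \ref{propminor} is proved.

\section{Proof of Proposition \ref{propsparse}}\label{secsparse}

A \emph{chord} is a vector $(h,k)=\gamma(x)-\gamma(y)$ with $x,y\in A$ and $x\neq y$. Since $x$ and $y$ are positive, the chord determines them. Note that $k=h(x^2+xy+y^2)$.

Following \cite{LW}, let
$$
\V=\gamma(A)+\gamma(A)+\gamma(A),\qquad |\V|\leq M^3,
$$
and let $\Gamma$ be the graph on $\V$ in which two points are adjacent if they differ by a chord. For a graph $\mathcal H$, let $e(\mathcal H)$ be the number of ordered adjacent pairs, and define $\tau$ by $e(\Gamma)=\tau M^4$.

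The quantity $M^4E(A)$ counts the solutions in $A$ of $\sum_{i\leq4}\gamma(x_i)=\sum_{i\leq 4}\gamma(y_i)$. By Lemma \ref{lem6}, there are $\lesssim M^4$ solutions with $x_4=y_4$, and $\lesssim e(\Gamma)$ others. So it suffices to prove that
\begin{equation}\label{taugoal}
\tau\lesssim N^{2/5}+M^{1/2}.
\end{equation}

A \emph{column} is a vertical line. Call an edge \emph{simple} if each endpoint is the only neighbor of the other in its column. The following lemma is contained in the proof of \cite[Proposition 2.2]{LW}.

\begin{lemma}\label{lemcol}
The number of edges of $\Gamma$ that are not simple is $\lesssim M^{9/2}$.
\end{lemma}

\begin{proof}
Let $\xi\neq\xi'$ lie in one column, and let $\eta$ be adjacent to both. Then $\xi-\eta=\gamma(x+h)-\gamma(x)$ and $\xi'-\eta=\gamma(y+h)-\gamma(y)$ with the same $h$. Thus $\xi-\xi'=(0,3h(x-y)(x+y+h))$, and there are $\lesssim 1$ choices for $\eta$.

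Let $\V_s$ be the part of $\V$ in the column $s$, and let $d_s(\eta)$ be the number of neighbors of $\eta$ in $\V_s$. We have shown that $\sum_\eta d_s(\eta)(d_s(\eta)-1)\lesssim|\V_s|^2$. By the Cauchy--Schwarz inequality,
$$
\sum_{\eta:\ d_s(\eta)\geq2}d_s(\eta)\lesssim|\V|^{1/2}|\V_s| .
$$
Summing over $s$ gives the lemma.
\end{proof}

Each vertex meets at most $2N$ simple edges. Hence
\begin{equation}\label{LWbound}
\tau\lesssim M^{1/2}+N/M ,
\end{equation}
which proves (\ref{taugoal}) for $M\geq N^{3/5}$. For smaller sets we use the fact that $h$ divides $k$.

\begin{lemma}\label{lempoly}
Let $\mathcal H$ be a subgraph of $\Gamma$ with $n$ vertices, whose edges are simple and use at most $\sigma$ different chords. Suppose that each edge is labeled by a prime dividing both coordinates of its chord, and that no label occurs more than $\kappa$ times at any vertex. Then
$$
e(\mathcal H)\lesssim\kappa\left(n^{3/2}+n^{4/3}\sigma^{1/3}\right).
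$$
\end{lemma}

\begin{proof}
We may assume that $\mathcal H$ has an edge. Put $\Delta=\lceil e(\mathcal H)/(2n\kappa)\rceil$. Pass to a subgraph of minimum degree at least $e(\mathcal H)/(2n)$, and let $n_0\leq n$ be its number of vertices. At each vertex of this subgraph choose $\Delta$ edges with distinct labels. We must show that
\begin{equation}\label{Delta}
\Delta\lesssim n_0^{1/2}+(\sigma n_0)^{1/3}.
\end{equation}
Let $C$ be a large absolute constant. We may assume that $\Delta\geq Cn_0^{1/2}\log N$. Put
$$
d=\lceil Cn_0\Delta^{-1}\log N\rceil,\qquad \theta=d^2/(8n_0)\leq 1 .
$$

We first show that all vertices lie on a curve of degree at most $d$. Select each vertex independently with probability $\theta$. We have $\theta\Delta\geq\frac18Cd\log N$ and $n_0\leq 9N^4$. By the inequalities of Markov and Chernoff, there is an outcome in which at most $d^2/4$ vertices are selected, and in which every vertex has at least $\theta\Delta/2$ chosen edges leading to selected vertices.

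There are at least $d^2/2$ monomials of degree at most $d$ in two variables, and each has size $N^{O(d)}$ on $\V$. Siegel's lemma states that $a$ homogeneous linear equations in $b\geq2a$ unknowns, with integer coefficients bounded by $X\geq1$, have a nonzero integer solution bounded by $bX$. It gives a nonzero integer polynomial $\Phi$ of degree at most $d$, with coefficients of size $N^{O(d)}$, that vanishes at the selected vertices.

If a vertex $\eta$ is joined to a selected vertex by an edge with label $p$, then $p\mid\Phi(\eta)$. So $\Phi(\eta)$ is divisible by at least $\frac1{16}Cd\log N$ distinct primes, while $|\Phi(\eta)|\leq N^{O(d)}$. For large $C$ this forces $\Phi(\eta)=0$.

Now let $Y_1,Y_2,\dots$ be the distinct irreducible components of $\Phi=0$ over $\mathbb C$. Their degrees $d_i$ sum to at most $d$. Assign each vertex to one component containing it. Consider an ordered edge from $\eta\in Y_i$ to $\eta+z\in Y_j$, where $z$ is a chord.

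If $Y_i+z\neq Y_j$, then B\'ezout's theorem leaves at most $d_id_j$ choices of $\eta$ for given $(z,i,j)$. There are at most $\sigma d^2$ such edges in all.

Suppose that $Y_i+z=Y_j$. We claim that there are $\lesssim 1$ choices of $z$ for given $\eta$ and $j$. If $Y_i$ is not a line, it is not invariant under any nonzero translation, so $z$ is unique. If $Y_j$ is a vertical line, $z$ is unique because the edges are simple. In the remaining case $z=(h,k)$ lies on the non-vertical line $Y_j-\eta$. If this line contains two chords, it has an equation $c_1k=c_2h+c_3$ with integers $c_i$ of size $N^{O(1)}$ and $c_1\neq0$. If $c_3\neq 0$, then $h\mid c_3$, and $h$ determines $k$. If $c_3=0$, then $x^2+xy+y^2=c_2/c_1$, which has $\lesssim 1$ solutions. The claim follows, so there are $\lesssim n_0d$ edges of this kind.

Altogether $n_0\Delta\lesssim\sigma d^2+n_0d$. Since $d\lesssim n_0/\Delta$, we obtain $\Delta^3\lesssim\sigma n_0+n_0\Delta$, which gives (\ref{Delta}).
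\end{proof}

We return to (\ref{taugoal}). We may assume that $N$ is large, that $M\leq N^{3/5}$, and that $\tau\geq N^{2/5}$.

First we find many edges whose $h$ has a large prime factor. For $\zeta\in\Z^2$, let $\rho(\zeta)$ be the number of $x\in A$ with $\zeta-\gamma(x)\in\V$. Ordered edges correspond bijectively to a point $\zeta$ together with two distinct such elements $x,y$. Hence
$$
\sum_\zeta\rho(\zeta)(\rho(\zeta)-1)=\tau M^4,\qquad\sum_\zeta\rho(\zeta)\leq M^4 .
$$
In particular $\tau\leq M$, and the points with $\rho(\zeta)>\tau/2$ account for at least half of the edges. For such a point and a prime $p\in(\tau/8,\tau/4]$, the number of pairs with $p\mid x-y$ is at least
$$
\rho(\zeta)^2/p-\rho(\zeta)\geq\rho(\zeta)^2/(2p).
$$
An integer $0<|h|<N$ has at most two prime factors in this range. Summing over $p$ and $\zeta$, we find $\gg\tau M^4/\log N$ edges for which $h$ has such a factor. Let $\Gamma'$ be the graph formed by those of them that are simple. By Lemma \ref{lemcol},
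\begin{equation}\label{Gprime}
\tau M^4\lesssim M^{9/2}+e(\Gamma').
\end{equation}

Label each edge of $\Gamma'$ by the least prime $p\in(\tau/8,\tau/4]$ dividing $h$. Let $q$ be the product of the distinct primes other than $3$ that divide $h/p$. Then $q\leq 8N/\tau\leq X$, where $X=8N^{3/5}$. Let $\Gamma_q$ consist of the edges with a given $q$.

The edges of $\Gamma_q$ at a vertex have distinct values of $h$. So a label occurs there at most twice as often as there are integers up to $N$ composed of primes dividing $3q$. For every $\e>0$, the number of such integers is at most
$$
N^\e\prod_{p\mid3q}(1-p^{-\e})^{-1}\leq C_\e N^{2\e}.
$$
Thus Lemma \ref{lempoly} applies to subgraphs of $\Gamma_q$ with $\kappa\lesssim 1$.

Let $\sigma_q$ be the number of chords with $q\mid h$. The divisor bound gives $\sum_q\sigma_q\lesssim M^2$. Every edge of $\Gamma_q$ joins two points that are congruent modulo $q$. Let $n_c$ be the number of points of $\V$ in the class $c\in(\Z/q\Z)^2$. Then $\sum_cn_c\leq M^3$. Using $|F_A|\leq M$ and Lemma \ref{lemq}, with $c_b$ the number of elements of $A$ in the class $b$, we get
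$$
\sum_cn_c^2\leq\frac1{q^2}\sum_{i,j\bmod q}\Big|F_A\Big(\frac iq,\frac jq\Big)\Big|^6\lesssim M^2(M+\sigma_q)^2 .
$$
Applying Lemma \ref{lempoly} in each class, and then H\"older's inequality, gives
$$
e(\Gamma_q)\lesssim\sum_c\left(n_c^{3/2}+\sigma_q^{1/3}n_c^{4/3}\right)\lesssim M^{5/2}(M+\sigma_q)+M^{8/3}\sigma_q^{1/3}(M+\sigma_q)^{2/3}.
$$
Since $M\leq X$, we have $\sum_{q\leq X}(M+\sigma_q)\lesssim MX$. Summing over $q$ with H\"older's inequality once more, we obtain
$$
e(\Gamma')\lesssim M^{7/2}X+M^4X^{2/3}.
$$
Finally $M\geq\tau\geq N^{2/5}$, so both terms are $\ll M^4N^{2/5}$. Together with (\ref{Gprime}) this proves (\ref{taugoal}), and Proposition \ref{propsparse} follows.

\end{document}
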